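\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\title[Periodic supersonic jets]{Periodic supersonic jets without shocks for the three-dimensional steady compressible Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}
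\subjclass[2020]{Primary: 35Q31, 35R35, 76J20; Secondary: 35B10, 37K55}
\keywords{Compressible Euler equations, supersonic jet, transonic characteristic discontinuity, Prandtl's cells, small divisors, Nash--Moser iteration}

\begin{document}

\begin{abstract}
We study a round supersonic jet in an atmosphere at rest. In 1904 Prandtl found, by linearization, that such a jet can be an infinite chain of identical cells. We prove that this pattern survives nonlinear steepening. For every polytropic gas, and every supersonic Mach number outside a closed countable set, the steady Euler system has uncountably many smooth, exactly periodic, non-uniform jets of arbitrarily small amplitude. Each is bounded by a transonic characteristic discontinuity. This is a quasilinear free-boundary problem with small divisors, and its linear frequencies, the zeros of a Bessel function, depend on no parameter. The proof combines a Nash--Moser iteration in characteristic coordinates, a choice of frequencies by continued fractions, and a continuation to Mach number zero which controls all possible resonances.
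\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with a steady supersonic stream of gas which has left a round nozzle and flows on through still gas. The surface of the stream is a free boundary on which the pressure is given. A wave in the jet is reflected from this surface, converges on the axis, and returns to the surface, infinitely many times. We ask whether a non-uniform flow of this kind can go on for ever without forming a shock.

For a polytropic gas with exponent $\gamma>1$, the steady Euler system in $\R^3$ is
\begin{equation}\label{euler}
\begin{gathered}
\operatorname{div}(\rho\bv)=0,\qquad \operatorname{div}(\rho\bv\otimes\bv)+\nabla p=0,\\
\operatorname{div}\Big(\rho\bv\Big(\frac{|\bv|^2}{2}+\frac{\gamma p}{(\gamma-1)\rho}\Big)\Big)=0,
\end{gathered}
\end{equation}
where $\rho$, $\bv$ and $p$ are the density, velocity and pressure. Let $x$ be the coordinate along the axis of the jet and $r$ the distance from the axis. We consider axisymmetric flows without swirl, $\bv=v^x\mathbf e_x+v^r\mathbf e_r$, in a domain $\{r<R(x)\}$. Outside this domain the gas is at rest at a constant pressure $\bar p$. The Rankine--Hugoniot conditions on the surface are
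\begin{equation}\label{bc}
p=\bar p,\qquad v^r=R'(x)v^x\qquad\text{on } r=R(x).
\end{equation}

\begin{definition}
A \emph{smooth jet} consists of a positive function $R\in C^\infty(\R)$ and a solution of \eqref{euler}, \eqref{bc} which is $C^\infty$ in $\{x\in\R,\ r\le R(x)\}$ and satisfies $\rho,p>0$ and $v^x>\sqrt{\gamma p/\rho}$ there.
\end{definition}

Together with the still gas, a smooth jet is a weak solution of \eqref{euler} in $\R^3$ which produces no entropy. Its surface is a transonic characteristic discontinuity.

The jets that we construct have constant entropy and constant Bernoulli function. We choose units in which $\rho=|\bv|=1$ on the surface and the mass flux is $\pi$. If $M>1$ is the Mach number on the surface, then $p=\rho^\gamma/(\gamma M^2)$ and $\bar p=1/(\gamma M^2)$. The \emph{background solution} is the uniform jet $R=1$, $\rho=1$, $\bv=\mathbf e_x$. Let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_0$, and set
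\[
j=j_1=2.4048255577\ldots,\qquad \beta=\sqrt{M^2-1}.
\]
Prandtl \cite{Pr} observed that the problem linearized at the uniform jet has a solution with pressure $J_0(jr)\cos(jx/\beta)$. Its period $2\pi\beta/j$, about $1.306\,\beta$ diameters, is the classical formula for the length of a jet cell; see also Pack \cite{Pa}. Our result is that Prandtl's solution is the leading term of exact solutions.

\begin{theorem}\label{main}
For each $\gamma>1$ there is a closed countable subset $\mathcal N_\gamma$ of $(1,\infty)$ with the following property. Let $M\in(1,\infty)\setminus\mathcal N_\gamma$. There is a set $\Omega\subset\R\setminus\{j\}$, with uncountably many points in every neighborhood of $j$, such that to each $\omega\in\Omega$ there corresponds a smooth jet which is irrotational, isentropic and periodic in $x$. Its least period $L$, radius and pressure satisfy
\begin{align}
L&=\frac{2\pi\beta}{j}+O(\e^2),\qquad R(x)=1+\e\cos\frac{2\pi x}{L}+O(\e^2),\label{asym1}\\
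p&=\bar p-\e\,\frac{j\,J_0(jr)}{\beta^2J_1(j)}\cos\frac{2\pi x}{L}+O(\e^2).\label{asym2}
\end{align}
Here $\e>0$ is comparable to $|\omega-j|^{1/2}$, and the errors are $O(\e^2)$ in every $C^\ell$ norm.

A Mach line which runs from the axis to the surface and back advances, on average over many reflections, by $\omega/\pi$ periods. In particular, different values of $\omega$ give jets which are not related by translation or scaling.
\end{theorem}

\begin{remark}
The part $x<0$ of the surface may be regarded as the wall of a nozzle. The theorem then gives global classical solutions of the initial-value/free-boundary problem for the jet, and their waves do not decay downstream. These are special solutions. We do not assert that they are stable, or that general exit data give a global jet. The set $\Omega$ that we construct has Lebesgue measure zero. The set $\mathcal N_\gamma$ is finite if $J_0(kj)\ne0$ for all integers $k\ge2$; the theorem does not assume this.
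\end{remark}

We now review earlier work. Plane supersonic flow which separates from a single corner into still gas is well understood. Its global stability in $BV$ was proved by Chen, Kukreja and Yuan \cite{CKY1,CKY2} when the pressures match, by Kukreja, Yuan and Zhao \cite{KYZ} when a strong shock is attached to the corner, and by Ding and Yuan \cite{DY} when a strong rarefaction wave is attached. In these problems the supersonic region is infinitely wide, and a wave reflected from the free boundary does not come back to it. In three dimensions, weak linear stability of the transonic discontinuity was studied by Wang and Yuan \cite{WY}.

Much less is known about jets of finite width. Courant and Friedrichs \cite[\S148]{CF} describe how the expansion waves in a plane jet return from the surface as compression waves and form shocks, which spoil the periodic pattern. Rigorous constructions cover the first wave interactions; see Chen and Qu \cite{CQ} and Pandey and Raja Sekhar \cite{PR}. Global solutions are known for subsonic jets \cite{ACF,Li}, and for supersonic flows in expanding nozzles \cite{WX}, where the expansion prevents shocks. To our knowledge, Theorem \ref{main} gives the first jets of finite cross-section in still gas of positive pressure which are supersonic for all $x$ and are not parallel flows. The closest work in spirit is that of Temple and Young \cite{TY} on time-periodic plane sound waves. There a generic non-constant entropy profile makes the linear frequencies non-resonant. Here the entropy is constant, and it is the focusing at the axis that detunes the harmonics.

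The proof has to overcome two difficulties. First, the equation is quasilinear and singular on the axis, and the linearized operator has the small divisors $j_n^2-\omega^2k^2$. We fix the rotation number of the Mach lines instead of the period, and we make the characteristic coordinates part of the unknown. The linearized operator then becomes a radial wave operator with bounded potentials in the interior and on the boundary.

Second, the linear problem is the same for every gas and every Mach number. So no parameter can be used to make it non-resonant, and we know of no way to rule out an exact resonance $kj=j_n$. We show that any such resonance has $k\ge323$, and that it is destroyed at second order in the amplitude unless $M$ is a zero of a certain rational function. To see that this function is not identically zero, we evaluate it at $M=0$, where the interior equation is linear.

Several tools are borrowed. The iteration is Moser's \cite{Mo1}, with a counterterm as in \cite{Mo2} and an approximate inverse as in Zehnder \cite{Ze}. The separation of singular sites goes back to Craig and Wayne \cite{CW}; see also Berti and Bolle \cite{BB}. Frequencies of constant type were used for semilinear equations by Bambusi \cite{Ba}. Straightening a characteristic field inside a Nash--Moser scheme is an idea from the theory of water waves \cite{IPT,IP}.

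The paper is organized as follows. In \S\ref{S2} we reduce the problem to a scalar equation and introduce characteristic coordinates. In \S\ref{S3} we construct approximate solutions and choose the frequencies. The linearized operator is inverted in \S\ref{S4}, and Theorem \ref{main} is proved in \S\ref{S5}. The appendix, \S\ref{S6}, contains the computation at $M=0$.

\section{Reduction of the Problem and Background Solutions}\label{S2}

\subsection{Streamline coordinates}
Set $\kappa=\beta^{-2}$. In terms of the speed $q=|\bv|$ and the mass flux density $m=\rho q$, Bernoulli's law reads
\begin{equation}\label{bern}
\frac{1+\kappa}{2}(q^2-1)+\frac{\kappa}{\gamma-1}\Big(\Big(\frac mq\Big)^{\gamma-1}-1\Big)=0.
\end{equation}
The $q$-derivative of the left side at $m=q=1$ equals $1$. So, for every real $\kappa$, \eqref{bern} defines an analytic function $q(m)$ near $m=1$. Its Taylor coefficients are polynomials in $\kappa$, and $q(1)=1$, $q'(1)=-\kappa$. Put
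\[
P(m)=-\int_1^m\sigma q'(\sigma)\,d\sigma,
\]
which is $p-\bar p$ when $\kappa>0$. We allow all $\kappa\ne0$ until the end of \S\ref{S32}. The value $\kappa=-1$ corresponds to $M=0$.

We denote the stream function by $\psi=y^2/2$, $0\le y\le1$, and seek the streamlines in the form
\[
r=y\big(1+w(\xi,y)\big),\qquad \xi=\nu x/\beta\in\T=\R/2\pi\Z .
\]
The number $\nu$ is unknown. The function $w$ is defined on $\mathbb S=\T\times[-1,1]$ and is even in both variables. Define
\[
a=(1+w)(1+w+yw_y),\qquad b=\nu yw_\xi,\qquad m=\frac{\sqrt{1+\kappa b^2}}{a},
\]
and, with $q=q(m)$ and $P=P(m)$,
\begin{equation}\label{EB}
\cE_\nu(w)=\nu^2\partial_\xi\Big(\frac{q\,w_\xi}{\sqrt{1+\kappa b^2}}\Big)+\frac{1+w}{\kappa}\,\frac{\partial_yP}{y},
\qquad \cB_\nu(w)=\frac{1+w}{\kappa}P .
\end{equation}
Note that $\cE_\nu(w)$ is a smooth function of $y$, $\nu$, $w_y/y$ and the derivatives of $w$ up to order two.

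\begin{lemma}\label{Lred}
Let $\kappa>0$, and let $w$ be smooth, even and small in $C^1$. If $\cE_\nu(w)=0$ in $\mathbb S$ and $\cB_\nu(w)=0$ on $y=1$, then $w$ defines a smooth irrotational isentropic jet of period $2\pi\beta/\nu$.
\end{lemma}

\begin{proof}
Since $w$ is even in $y$, the map $(x,\mathbf y)\mapsto(x,(1+w)\mathbf y)$, where $\mathbf y\in\R^2$ and $|\mathbf y|=y\le1$, is a smooth diffeomorphism onto its image. We have $r_x=\sqrt\kappa\,b$. Define
\[
\rho=\frac mq,\qquad p=\bar p+P,\qquad \bv=\frac{q(\mathbf e_x+r_x\mathbf e_r)}{\sqrt{1+r_x^2}}.
\]
These fields are smooth across the axis and are close to the background. Since $\rho v^xrr_y=y$, the function $\psi$ is a stream function, and mass is conserved. By the chain rule,
\[
\bv\cdot\nabla v^r+\rho^{-1}\partial_rp=\kappa\,y\,v^x\cE_\nu(w)=0.
\]
Bernoulli's law gives the component of the momentum equation along $\bv$, and also the energy equation. It further gives $\bv\times\operatorname{curl}\bv=0$, so the vorticity, which is azimuthal, vanishes. The surface $y=1$ is a stream surface, and $P=0$ on it.
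\end{proof}

\subsection{Linear modes of the background solution}
Let $I=\kappa^{-1}ya(P+mq)$. Since $\frac{d}{dm}(P+mq)=q$, direct differentiation gives
\[
y^3\cE_\nu(w)=\partial_\xi I_{w_\xi}+\partial_yI_{w_y}-I_w,\qquad y^2\cB_\nu(w)=I_{w_y}.
\]
The symmetric matrix $A^{ik}=y^{-3}I_{w_iw_k}$, $i,k\in\{\xi,y\}$, is smooth. Its diagonal entries are even, and $A^{\xi y}$ is odd, in each variable. Summing over repeated indices, we have
\begin{equation}\label{lin}
\begin{aligned}
\cE_\nu'(w)\dot w&=y^{-3}\partial_i(y^3A^{ik}\partial_k\dot w)+c_0\dot w,\\
\cB_\nu'(w)\dot w&=A^{yk}\partial_k\dot w+b_0\dot w\qquad\text{on }y=1,
\end{aligned}
\end{equation}
where $c_0=\cE'_\nu(w)1$ and $b_0=\cB_\nu'(w)1$. At $w=0$ we find $A=\operatorname{diag}(\nu^2,-1)$, $c_0=0$ and $b_0=-2$, for all $\kappa$.

From now on $(t,s)$ denotes a second set of coordinates on $\mathbb S$, and $\Delta=\partial_s^2+3s^{-1}\partial_s$ is the radial Laplacian of $\R^4$. Under the condition $u_s+2u=0$ at $s=1$, the operator $-\Delta$ has the eigenvalues $j_n^2$. The eigenfunctions
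\[
e_n(s)=\frac{\sqrt2\,J_1(j_ns)}{sJ_1(j_n)},\qquad e_n(1)=\sqrt2,
\]
form an orthonormal basis of $L^2((0,1),s^3ds)$. Let $\phi_{kn}$, for $k\ge0$ and $n\ge1$, be $e_n(s)\cos kt$ normalized in $L^2(\T\times(0,1),s^3dt\,ds)$. Orthogonality always refers to this space. We write
\[
D_{kn}=j_n^2-\omega^2k^2,\qquad \phi(t,s)=\frac{J_1(js)}{sJ_1(j)}\cos t .
\]
The function $\phi$ is Prandtl's mode. We shall use the following bounds of Hethcote \cite{He}:
\begin{equation}\label{heth}
0\le j_n-\frac{\pi}{4}(4n-1)\le\frac{1}{2\pi(4n-1)}.
\end{equation}
Since $|D_{kn}|\ge|j_n-\omega k|^2$, they imply that
\begin{equation}\label{sumD}
\sum_{n\ge1}(1+|D_{kn}|)^{-1}\le C\qquad\text{for all }k.
\end{equation}

\subsection{Characteristic coordinates}
A function on $\mathbb S$ is called \emph{even} if it is even in both variables. A vector field $\zeta=(\zeta^t,\zeta^s)$ is \emph{admissible} if $\zeta^t$ is odd in $t$ and even in $s$, while $\zeta^s$ is even in $t$, odd in $s$, and zero at $s=\pm1$.

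Fix $\omega$ near $j$. The unknown is $Z=(W,H,\nu,\lambda)$. Here $W$ is an even function, $\nu$ and $\lambda$ are real numbers, and $H=(\xi(t,s),y(t,s))$ is a diffeomorphism of $\mathbb S$ such that $H-\mathrm{id}$ is admissible and small. Put $w=W\circ H^{-1}$ and
\[
\mu=(y/s)^3\det DH,\qquad G=\mu\,DH^{-1}(A\circ H)DH^{-\top},\qquad \chi=\sqrt{-G^{ss}}.
\]
We shall solve $\cF(Z)=0$, where
\begin{equation}\label{F}
\begin{aligned}
\cF_1&=(\cE_\nu(w)+\lambda\phi)\circ H,&\qquad \cF_2&=\cB_\nu(w)\circ H|_{s=1},\\
\cF_3&=G^{ts}/\chi^2,&\cF_4&=G^{tt}/\chi^2-\omega^2 .
\end{aligned}
\end{equation}
The component $\cF_3$ is odd in both variables, and the others are even. The equations $\cF_3=\cF_4=0$ say that the characteristics, which are the Mach lines, are the lines $t\pm\omega s=\mathrm{const}$. The number $\lambda$ is a counterterm, and it will be made to vanish at the end. The background solution is $Z_0=(0,\mathrm{id},\omega,0)$.

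We write $\|\cdot\|_\ell$ for $C^\ell$ norms. The $C^\ell$ norm of an even function is equivalent to that of the corresponding radial function on $\T\times B$, where $B$ is the unit ball of $\R^4$. The letter $d$ denotes a fixed loss of derivatives, which is independent of $\ell$ and may be increased finitely many times. The constants $c$, $C$ and $C_\ell$ do not depend on $\omega$ or on the amplitude $\e$ introduced below.

We call $\Phi(Z)$ \emph{tame} if it is obtained from $Z$ by finitely many operations of four kinds: differentiation, composition with a given smooth function, restriction to $s=1$, and division by $s$ of a function which is odd in $s$. The last operation costs one derivative, because $g(s)/s=\int_0^1g'(\theta s)\,d\theta$. By the chain rule, $\cF$ is tame. On a fixed $C^d$ neighborhood of $Z_0$, every tame $\Phi$ satisfies the standard estimates \cite[Part II]{Ha}
\begin{equation}\label{tame}
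\begin{gathered}
\|\Phi(Z)\|_\ell\le C_\ell(1+\|Z-Z_0\|_{\ell+d}),\qquad \|D^2\Phi(Z)(\dot Z,\dot Z)\|_0\le C\|\dot Z\|_d^2,\\
\|D\Phi(Z)\dot Z\|_\ell\le C_\ell\big(\|\dot Z\|_{\ell+d}+\|Z-Z_0\|_{\ell+d}\|\dot Z\|_d\big).
\end{gathered}
\end{equation}

The next lemma shows that $D\cF$ is triangular, up to an error proportional to $\cF$.

\begin{lemma}\label{Lstr}
Write a variation $\dot Z=(\dot W,\dot H,\dot\nu,\dot\lambda)$ in the form
\begin{equation}\label{good}
\dot H=(DH)\zeta,\qquad \dot W=u/\chi+\zeta\cdot\nabla W,
\end{equation}
with $\zeta$ admissible and $u$ even. Then $D\cF(Z)=\cT(Z)+\cS(Z)$, where
\begin{align}
\Big(\frac\mu\chi\,\cT_1\dot Z,\ -\frac{\xi_t}{\chi}\,\cT_2\dot Z\Big)&=\cL u+\dot\lambda F^\lambda+\dot\nu F^\nu,\label{T12}\\
(\cT_3\dot Z,\ \cT_4\dot Z)&=\cC\zeta+\Gamma u+\dot\nu\,\Gamma^\nu,\label{T34}\\
\|\cS(Z)\dot Z\|_0&\le C\|\cF(Z)\|_d\|\dot Z\|_d.\label{Serr}
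\end{align}
Here $\Gamma=(\Gamma_3,\Gamma_4)$ is a first-order differential operator, and
\begin{align*}
\cL u&=\big(\omega^2u_{tt}-\Delta u+Vu,\ (u_s+2u+hu)|_{s=1}\big),\\
\cC\zeta&=\big(\zeta^t_s-\omega^2\zeta^s_t,\ 2\omega^2(\zeta^s_s-\zeta^t_t)\big).
\end{align*}
The functions $V,h,F^\lambda,F^\nu,\Gamma^\nu$ and the coefficients of $\Gamma$ are tame. At $Z_0$ we have $\cS=0$, $V=h=0$, $F^\lambda=(\phi,0)$, $F^\nu=0$ and $\Gamma^\nu=(0,2\omega)$.
\end{lemma}

\begin{proof}
First let $\zeta=0$, so that $\dot w\circ H=u/\chi$. Changing variables in \eqref{lin} gives
\begin{align*}
\mu\,(\cE_\nu'\dot w)\circ H&=s^{-3}\partial_i\big(s^3G^{ik}\partial_k(u/\chi)\big)+\mu(c_0\circ H)u/\chi,\\
\xi_t\,(\cB_\nu'\dot w)\circ H&=G^{sk}\partial_k(u/\chi)+\xi_t(b_0\circ H)u/\chi\qquad\text{on }s=1,
\end{align*}
where now $i,k\in\{t,s\}$. By definition,
\[
\hat G:=\frac{G}{\chi^2}=\begin{pmatrix}\omega^2&0\\0&-1\end{pmatrix}+\begin{pmatrix}\cF_4&\cF_3\\ \cF_3&0\end{pmatrix}.
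\]
The terms coming from the second matrix are put into $\cS$. They satisfy \eqref{Serr}, since $\cF_3$ is odd in $s$. The first matrix yields $\cL u$, with
\[
V=\frac{\mu(c_0\circ H)}{\chi^2}-\frac{\omega^2\chi_{tt}-\Delta\chi}{\chi},\qquad
h=-2-\frac{\chi_s}{\chi}-\frac{\xi_t(b_0\circ H)}{\chi^2}\quad(s=1).
\]
The variations of $\lambda$ and $\nu$ give
\[
F^\lambda=\Big(\frac\mu\chi\,\phi\circ H,\ 0\Big),\qquad
F^\nu=\Big(\frac\mu\chi\,(\partial_\nu\cE_\nu)\circ H,\ -\frac{\xi_t}\chi\,(\partial_\nu\cB_\nu)\circ H\Big).
\]
The variation of $A$ with $w$ and $\nu$ gives $\Gamma u+\dot\nu\Gamma^\nu$.

Next let $u=0$ and $\dot\nu=\dot\lambda=0$. This variation is obtained by composing $W$ and $H$ with the flow of $\zeta$, which leaves $w$ unchanged. Hence $\cF_1$ and $\cF_2$ vary by $\zeta\cdot\nabla\cF_1$ and $\zeta^t\partial_t\cF_2$. The matrix $\hat G$ varies by
\[
\zeta\cdot\nabla\hat G-(D\zeta)\hat G-\hat G(D\zeta)^\top+2(\zeta^s_s-\cF_3\zeta^s_t)\hat G,
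\]
where the last coefficient is fixed by $\hat G^{ss}=-1$. The $ts$ and $tt$ entries form $\cC\zeta$, up to terms which satisfy \eqref{Serr}.
\end{proof}

\begin{lemma}\label{LC}
Let $g_3$ be odd in both variables, and let $g_4$ be even with mean zero on $\mathbb S$. If $|\sin k\omega|\ge\eta/k$ for all $k\ge1$, with $0<\eta\le1$, then $\cC\zeta=(g_3,g_4)$ has a unique admissible solution, and
\[
\|\zeta\|_\ell\le C_\ell\,\eta^{-1}\|(g_3,g_4)\|_{\ell+3}.
\]
If the data contain only finitely many harmonics in $t$, then a solution with the same harmonics exists as soon as $\sin k\omega\neq0$ for the nonzero ones.
\end{lemma}

\begin{proof}
Put $\zeta^\pm=\zeta^t\pm\omega\zeta^s$ and $g^\pm=g_3\pm g_4/(2\omega)$. The equations become $(\partial_s\mp\omega\partial_t)\zeta^\pm=g^\pm$. With the odd function $\zeta^0(t)=\zeta^t(t,0)$, their solution is
\[
\zeta^\pm(t,s)=\zeta^0(t\pm\omega s)+\int_0^sg^\pm\big(t\pm\omega(s-\sigma),\sigma\big)\,d\sigma,
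\]
and it has the required parities. The condition $\zeta^+=\zeta^-$ at $s=1$ says that $\zeta^0(t+\omega)-\zeta^0(t-\omega)$ is a given even function, whose mean is a multiple of the mean of $g_4$. We solve this equation by Fourier series. The divisors are $2\sin k\omega$.
\end{proof}

\section{Construction of Approximate Solutions}\label{S3}

\subsection{Singular sites}\label{S31}
In this subsection and in \S\ref{S33}, the letters $p$ and $q$ denote integers. We recall two facts on continued fractions \cite{Kh}. Let $\alpha=[a_0;a_1,\ldots]$ have the convergents $p_l/q_l$. If $k|k\alpha-p|<1/2$, then $(p,k)=i(p_l,q_l)$ for some integers $i\ge1$ and $l\ge0$. In that case
\begin{equation}\label{leg}
k|k\alpha-p|=i^2q_l|q_l\alpha-p_l|>i^2\max\Big\{\frac1{a_{l+1}+2},\ \frac{q_l}{2q_{l+1}}\Big\}.
\end{equation}

We set $\alpha=4\omega/\pi$. A site $(k,n)\ne(1,1)$ is called \emph{singular} if $|D_{kn}|<1/20$, and \emph{regular} otherwise.

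\begin{lemma}\label{Lsites}
For $\omega$ close enough to $j$, the following statements hold.
\begin{itemize}
\item[(i)] $|\sin k\omega|\ge c$ for $1\le k\le322$.
\item[(ii)] Every singular site satisfies $k\ge323$ and $k|k\alpha-(4n-1)|<1/10$.
\item[(iii)] Distinct singular sites $(k,n)$ and $(k',n')$ satisfy $|k-k'|\ge3$.
\end{itemize}
\end{lemma}

\begin{proof}
We have
\[
\alpha_0:=4j/\pi=3.061918998\ldots=[3;16,6,1,1,1,18,\ldots],
\]
and the first denominators are $1,16,97,113,210,323$. By \eqref{leg}, $k|k\alpha_0-p|>1/8$ for $2\le k\le322$ and all $p$. The same holds for $\alpha$ near $\alpha_0$. Since $\alpha_0\notin\Z$, this proves (i).

A singular site clearly has $k\ge2$, and $|j_n-k\omega|<1/(40k)$. Put $p=4n-1$. By \eqref{heth}, $|k\alpha-p|<1$, so $p\ge3k$. Using \eqref{heth} again,
\[
k|k\alpha-p|\le\frac{1}{10\pi}+\frac{2}{3\pi^2}<\frac1{10}.
\]
This proves (ii). For two singular sites it follows that $|(k-k')\alpha-4(n-n')|<10^{-3}$. Since $\alpha$ and $2\alpha$ are not this close to $4\Z$, we obtain (iii).
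\end{proof}

\subsection{Power series and non-degeneracy}\label{S32}

\begin{lemma}\label{Lapp}
For $\kappa\ne0$ and $\omega$ near $j$ there is a polynomial
\[
Z^a=Z_0+\sum_{i=1}^{100}\e^i(W_i,H_i,\nu_i,\lambda_i)
\]
such that $W_1=\phi$, $\lambda_1=\omega^2-j^2$, and $\|\cF(Z^a)\|_\ell\le C_\ell|\e|^{101}$ for all $\ell$. Its coefficients are smooth in $(t,s,\omega)$ and are Laurent polynomials in $\kappa$. The functions $W_i$ and $H_i$ contain only harmonics $k\le i$ with $k\equiv i\pmod2$. Moreover $\nu_i=0$ for odd $i$, and $\lambda_i=0$ for even $i$.
\end{lemma}

\begin{proof}
At order $\e^i$ we must solve $\cT(Z_0)(W_i,H_i,\nu_i,\lambda_i)=g_i$, where $g_1=0$ and $g_i$ is determined by the lower orders. The map $\cF$ commutes with translations in $t$, except for the factor $\phi\circ H$, and this factor is multiplied by $\lambda$. By induction, $g_i$ contains only harmonics $k\le i$ with $k\equiv i\pmod 2$.

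For each such harmonic, \eqref{T12} is a Robin problem for $-\Delta-\omega^2k^2$ in $B$. If $k\ne1$, it is uniquely solvable by Lemma \ref{Lsites}(ii). If $k=1$ and $i>1$, it determines $W_i$ and $\lambda_i$ uniquely once we require $W_i\perp\phi$. For $i=1$ we take $W_1=\phi$, which forces $\lambda_1=\omega^2-j^2$. Next, the mean of the second equation in \eqref{T34} determines $\nu_i$. Then $H_i$ is given by Lemmas \ref{LC} and \ref{Lsites}(i).

The operators inverted here do not depend on $\kappa$, and the Taylor coefficients of $\cF$ at $Z_0$ are Laurent polynomials in $\kappa$. This gives the stated dependence on $\kappa$.
\end{proof}

Define $\tau=-\lambda_3|_{\omega=j}/(2j)$. The counterterm of $Z^a$ is
\begin{equation}\label{lam}
\lambda^a=\e\big(\omega^2-j^2-2j\tau\e^2+O(\e^4+\e^2|\omega-j|)\big).
\end{equation}
It vanishes along a curve $\omega=j+\tau\e^2+O(\e^4)$. The potentials of Lemma \ref{Lstr} satisfy, in every $C^\ell$ norm,
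\begin{equation}\label{Vexp}
(V,h)(Z^a)=\e(V_1,h_1)+\e^2(V_2,h_2)+O(|\e|^3+|\e||\omega-j|),
\end{equation}
where $V_i$ and $h_i$ are the coefficients at $\omega=j$. The pair $(V_1,h_1)$ contains only the harmonic $1$, and $(V_2,h_2)$ contains only the harmonics $0$ and $2$. We introduce the forms
\[
Q[V,h](u,u')=\int_\T\!\int_0^1Vuu's^3\,ds\,dt+\int_\T huu'\big|_{s=1}\,dt,\qquad Q_i=Q[V_i,h_i].
\]
Since $e_n(1)=\sqrt2$, we have
\begin{equation}\label{Qel}
|Q[V,h](\phi_{kn},\phi_{k'n'})|\le\|V\|_0+2\|h\|_0 .
\end{equation}
For a singular site $(k,n)$, define the second-order correction of the divisor by
\begin{equation}\label{dkn}
d_{kn}(\omega)=Q_2(\phi_{kn},\phi_{kn})-\sum_{k'=k\pm1}\ \sum_{n'\ge1}\frac{Q_1(\phi_{kn},\phi_{k'n'})^2}{D_{k'n'}}.
\end{equation}
The sites $(k',n')$ in this sum are regular, by Lemma \ref{Lsites}(iii). Hence \eqref{sumD} and \eqref{Qel} give
\begin{equation}\label{Cstar}
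|d_{kn}(\omega)|\le C_*,
\end{equation}
uniformly in the site and in $\omega$, and locally uniformly in $\kappa$.

We call an integer $k\ge2$ \emph{resonant} if $kj=j_n$ for some $n$. For such $k$ we put
\[
\tau_k=d_{kn}(j)-2j\tau k^2 .
\]
Both $\tau$ and $\tau_k$ are Laurent polynomials in $\kappa$.

\begin{lemma}\label{Lnd}
At $\kappa=-1$ we have $\tau\ne0$, and $\tau_k\ne0$ for every resonant $k$.
\end{lemma}

The proof is given in \S\ref{S6}. Let $\mathcal N_\gamma$ be the set of those $M>1$ for which $\tau$ or some $\tau_k$ vanishes at $\kappa=(M^2-1)^{-1}$. By Lemma \ref{Lnd}, each of these functions has finitely many zeros, so $\mathcal N_\gamma$ is countable. By \eqref{Cstar}, only finitely many $\tau_k$ can vanish near a point where $\tau\neq0$. Hence $\mathcal N_\gamma$ is closed in $(1,\infty)$. From now until the end of \S\ref{S5}, we fix $M\notin\mathcal N_\gamma$.

\subsection{Choice of the frequencies}\label{S33}
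The following lemma makes no assumption on the arithmetic nature of $j$.

\begin{lemma}\label{Lfreq}
Let $K>0$ and $\varsigma\in\{1,-1\}$. There are constants $K_0,c>0$ and a set $\Omega$, with uncountably many points in every neighborhood of $j$, such that each $\omega\in\Omega$ satisfies $\delta:=\varsigma(\omega-j)>0$ and
\begin{align}
|\sin k\omega|&\ge c\delta/k&&\text{for }k\ge1,\label{dio1}\\
|D_{kn}|&\ge K\delta&&\text{for }k\ge K_0,\ n\ge1.\label{dio2}
\end{align}
\end{lemma}

\begin{proof}
Let $E\subset(1,3)$ be the set of irrational numbers all of whose partial quotients, including the integer part, are $1$ or $2$. Its Hausdorff dimension exceeds $0.53$, by Good \cite{Go}. So its $0.53$-dimensional Hausdorff content is positive. We take $\alpha=4\omega/\pi$ of the form
\begin{equation}\label{cf}
\alpha=[a_0;a_1,\ldots,a_m,\theta]=\frac{p_m}{q_m}+\frac{(-1)^m}{q_m(q_m\theta+q_{m-1})},\qquad\theta\in E .
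\end{equation}
In each of the two cases below there is a small parameter $\eta$, which can be taken arbitrarily small, such that
\begin{equation}\label{eta}
c\eta\le\delta\le C\eta,\qquad \max_{1\le l\le m}a_l\le C/\eta,\qquad q_{m-1}q_m\le C/\eta.
\end{equation}

We first draw the consequences of \eqref{eta}. By \eqref{leg}, $k|k\alpha-p|\ge c\eta$ for all $k\ge1$ and all $p$, which gives \eqref{dio1}. For small $\eta$, \eqref{dio2} can fail only at a singular site. At such a site, Lemma \ref{Lsites}(ii) and \eqref{leg} give $(4n-1,k)=i(p_l,q_l)$ with $a_{l+1}>2$. Thus $l<m$, and
\[
k^2=i^2q_l^2\le q_lq_{l+1}\le C/\eta.
\]
In the range $\delta\le C\eta$, each such $k$ can be singular with at most one $n$. Therefore \eqref{dio2} holds provided that $\alpha$ avoids intervals $B_k$ with
\[
|B_k|\le CK\eta/k^2,\qquad K_0\le k\le C\eta^{-1/2}.
\]

\emph{Case 1: $\alpha_0$ is irrational.} Take a convergent $p/q$ of $\alpha_0$, with $q$ large, such that $0<\varsigma(p/q-\alpha_0)<q^{-2}$. A rational number has two finite expansions, whose lengths differ by one. So we may write $p/q=[a_0;\ldots,a_m]$ with $(-1)^m=\varsigma$. Then \eqref{eta} holds with $\eta=q^{-2}$, and $\eta/16\le|d\alpha/d\theta|\le\eta$. The excluded values of $\theta$ are covered by intervals whose lengths, raised to the power $0.53$, have a sum of at most
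\[
CK^{0.53}\sum_{k\ge K_0}k^{-1.06}.
\]
For large $K_0$, independent of $q$, this is less than the content of $E$. Hence uncountably many $\theta\in E$ remain.

\emph{Case 2: $\alpha_0$ is rational.} Write $\alpha_0=[a_0;\ldots,a_{m-1}]$ with $(-1)^{m-1}=\varsigma$. For small $\eta$, let $a_m$ run through the integers in $[1/\eta,2/\eta]$. Then \eqref{eta} holds. Different values of $a_m$ place $\alpha$ in non-overlapping intervals of length comparable to $\eta^2$. Each $B_k$ meets at most $2+CK/(\eta k^2)$ of these intervals. So at most $C\eta^{-1/2}+CK/(\eta K_0)$ values of $a_m$ are excluded. This is less than $1/(2\eta)$ if $K_0$ is large and $\eta$ is small. For any remaining $a_m$, every $\theta\in E$ is allowed.
\end{proof}

We apply the lemma with $\varsigma=\operatorname{sign}\tau$ and $K=2(C_*+1)/|\tau|$, and keep only the part of $\Omega$ which lies in a small neighborhood of $j$. For $\omega\in\Omega$ we define $\e_0>0$, and restrict the amplitude $\e$, by
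\begin{equation}\label{range}
\omega=j+\tau\e_0^2,\qquad |\e-\e_0|\le\e_0^2 .
\end{equation}

\begin{lemma}\label{Ldiv}
Assume \eqref{range}, with $\e_0$ small. Then $|D_{kn}+\e^2d_{kn}(\omega)|\ge c\e^2$ at every singular site.
\end{lemma}

\begin{proof}
For $k\ge K_0$, \eqref{dio2} gives $|D_{kn}|\ge(C_*+1)\e^2$, and we use \eqref{Cstar}. Only finitely many sites with $k<K_0$ can be singular. If $kj\ne j_n$, then $D_{kn}$ stays away from zero as $\omega\to j$. If $kj=j_n$, then
\[
D_{kn}+\e^2d_{kn}(\omega)=\e^2(\tau_k+o(1)),
\]
and $\tau_k\neq0$.
\end{proof}

\section{Inversion of the Linearized Operator}\label{S4}

Throughout this section we assume \eqref{range}, with $\e_0$ small, and
\begin{equation}\label{ball}
Z=Z^a+z,\qquad z\text{ smooth},\qquad \|z\|_d\le\e^3 .
\end{equation}

\subsection{The wave operator}

\begin{proposition}\label{Pwave}
For each pair $F=(f,g)$ of smooth even functions on $\mathbb S$ and $\T$, there are a unique smooth even function $u=\cG F\perp\phi$ and a unique number $\Lambda F$ such that
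\[
\cL u+(\Lambda F)(\phi,0)=F.
\]
For every $\ell\geq0$,
\begin{equation}\label{Gest}
\|\cG F\|_\ell+|\Lambda F|\le C_\ell\Big(\e^{-2}\|F\|_{\ell+d}+\e^{-4}\big(\e^3+\|z\|_{\ell+d}\big)\|F\|_d\Big).
\end{equation}
The smallness required of $\e_0$ does not depend on $\ell$.
\end{proposition}

\begin{proof}
\emph{Step 1: spaces.} Let $u_{kn}$ be the coefficients of $u$ in the basis $\phi_{kn}$, and put
\[
F_{kn}=\int_\T\!\int_0^1f\phi_{kn}s^3\,ds\,dt+\int_\T g\,\phi_{kn}(t,1)\,dt.
\]
Integration by parts shows that $\cL=D+Q[V,h]$, where $D=\operatorname{diag}(D_{kn})$ and forms are identified with their matrices. We must solve $(\cL u)_{kn}=F_{kn}$ for $(k,n)\ne(1,1)$, with $u_{11}=0$. The remaining equation then defines $\Lambda F$.

Set $\varpi_\ell(k)=(k+2\ell)^\ell$ and $\varpi_0=1$. We use the norms
\[
\|u\|_{X_\ell}^2=\sum\varpi_\ell(k)^2(1+|D_{kn}|)u_{kn}^2,\qquad
\|F\|_{Y_\ell}^2=\sum\frac{\varpi_\ell(k)^2F_{kn}^2}{1+|D_{kn}|}.
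\]
By \eqref{sumD} and the Cauchy--Schwarz inequality,
\[
\|u\|_{L^2}+\|u(\cdot,1)\|_{L^2(\T)}\le C\|u\|_{X_0}.
\]
By duality, $\|F\|_{Y_\ell}\le C_\ell\|F\|_\ell$, and $Q[V,h]$ maps $X_0$ to $Y_0$ with norm at most $C\|(V,h)\|_0$.

For $\ell\geq1$ we have $\varpi_\ell(k)\le2\varpi_\ell(k')$ if $|k-k'|\le1+k'/(2\ell)$, and $\varpi_\ell(k)\le C_\ell|k-k'|^\ell$ otherwise. Consequently $Q_1$ and $Q_2$ map $X_\ell$ to $Y_\ell$ with norms bounded independently of $\ell$. For general $V$ and $h$, expansion in Fourier series in $t$ gives
\begin{equation}\label{Qtame}
\|Q[V,h]u\|_{Y_\ell}\le C\|(V,h)\|_2\|u\|_{X_\ell}+C_\ell\|(V,h)\|_{\ell+2}\|u\|_{X_0},
\end{equation}
where $C$ does not depend on $\ell$.

\emph{Step 2: the principal part.} Consider $\cL^0=D+\e Q_1+\e^2Q_2$ on the sites other than $(1,1)$. Split it into blocks according to regular (r) and singular (s) sites. All bounds in this step are in the operator norms between the spaces $X_\ell$ and $Y_\ell$, and are uniform in $\ell$.

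The block $D_{\rm r}$ has an inverse of norm at most $21$. So $(\cL^0_{\rm rr})^{-1}=D_{\rm r}^{-1}+O(\e)$. The matrix $Q_1$ changes $k$ by exactly $1$, and $Q_2$ changes it by $0$ or $2$. By Lemma \ref{Lsites}(iii), it follows that $(Q_1)_{\rm ss}=0$, and that $(Q_2)_{\rm ss}$ and $(Q_1)_{\rm sr}D_{\rm r}^{-1}(Q_1)_{\rm rs}$ are diagonal. The Schur complement is therefore
\[
\cL^0_{\rm ss}-\cL^0_{\rm sr}(\cL^0_{\rm rr})^{-1}\cL^0_{\rm rs}=\operatorname{diag}\big(D_{kn}+\e^2d_{kn}(\omega)\big)+O(\e^3).
\]
On singular sites the factor $1+|D_{kn}|$ lies between $1$ and $2$. Lemma \ref{Ldiv} now shows that the Schur complement is invertible, and that
\begin{equation}\label{L0}
\|(\cL^0)^{-1}\|_{Y_\ell\to X_\ell}\le C\e^{-2}.
\end{equation}

\emph{Step 3: the remainder.} By \eqref{tame} and \eqref{Vexp}, $\cL=\cL^0+Q[\tilde V,\tilde h]$, where
\[
\|(\tilde V,\tilde h)\|_\ell\le C_\ell(\e^3+\|z\|_{\ell+d}),\qquad \|(\tilde V,\tilde h)\|_2\le C\e^3.
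\]
By \eqref{Qtame} and \eqref{L0}, the Neumann series converges in $X_0$, and then in every $X_\ell$. It gives a unique solution, with $\|u\|_{X_0}+|\Lambda F|\le C\e^{-2}\|F\|_0$ and
\begin{equation}\label{Xest}
\|u\|_{X_\ell}\le C_\ell\Big(\e^{-2}\|F\|_\ell+\e^{-4}\|(\tilde V,\tilde h)\|_{\ell+2}\|F\|_0\Big).
\end{equation}

\emph{Step 4: regularity in $s$.} Since $j_n^2\le|D_{kn}|+\omega^2k^2$, all $t$-derivatives of $u$ lie in $H^1(\T\times B)$. Moreover $u$ is a weak solution of the elliptic problem
\[
u_{tt}+\Delta u=(1+\omega^2)u_{tt}+Vu+(\Lambda F)\phi-f,\qquad (u_s+2u)|_{s=1}=g-hu.
\]
Applying elliptic regularity repeatedly to $u$ and its $t$-derivatives, we see that $u$ is smooth. The elliptic estimate, with the trace and product inequalities, gives
\begin{multline*}
\|u\|_{H^{\ell+2}}\le C_\ell\big(\|u_{tt}\|_{H^\ell}+\|u\|_{H^{\ell+1}}\\
+\|(V,h)\|_{\ell+1}\|u\|_{L^2}+\|F\|_{\ell+1}+|\Lambda F|\big).
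\end{multline*}
By interpolation in $B$, applied to each harmonic in $t$, the first two terms in the bracket are at most $\eta\|u\|_{H^{\ell+2}}+C_{\ell,\eta}\|u\|_{X_{\ell+2}}$ for any $\eta>0$. We choose $\eta$ small and use \eqref{Xest}. The embedding $H^{\ell+3}\subset C^\ell$ then gives \eqref{Gest}.
\end{proof}

\subsection{An approximate right inverse}

\begin{proposition}\label{Pinv}
The operator $\cT(Z)$ has a right inverse $\cR(Z)$, which depends continuously on $Z$ in $C^\infty$, such that for every $\ell$
\begin{equation}\label{Rest}
\|\cR(Z)g\|_\ell\le C_\ell\,\e^{-10}\big(\|g\|_{\ell+d}+\|z\|_{\ell+d}\|g\|_d\big).
\end{equation}
\end{proposition}

\begin{proof}
Given $g=(g_1,g_2,g_3,g_4)$, put $F=(\mu g_1/\chi,\,-\xi_tg_2/\chi)$ and
\[
u=\cG F-\dot\lambda\,\cG F^\lambda-\dot\nu\,\cG F^\nu .
\]
Write $\langle\cdot\rangle$ for the mean over $\mathbb S$. Suppose that $\dot\lambda$ and $\dot\nu$ satisfy
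\begin{equation}\label{2x2}
\begin{aligned}
\dot\lambda\,\Lambda F^\lambda+\dot\nu\,\Lambda F^\nu&=\Lambda F,\\
-\dot\lambda\,\langle\Gamma_4\cG F^\lambda\rangle+\dot\nu\,\langle\Gamma_4^\nu-\Gamma_4\cG F^\nu\rangle&=\langle g_4-\Gamma_4\cG F\rangle .
\end{aligned}
\end{equation}
The first equation makes the right side of \eqref{T12} equal to $F$. The second is the mean condition needed to solve $\cC\zeta=(g_3,g_4)-\Gamma u-\dot\nu\Gamma^\nu$ by Lemma \ref{LC}.

We claim that the matrix of \eqref{2x2} is $\operatorname{diag}(1,2\omega)+O(\e)$. We have $\cG(\phi,0)=0$, $\Lambda(\phi,0)=1$ and $\langle\Gamma_4^\nu\rangle=2\omega+O(\e)$. So it suffices to show that
\begin{equation}\label{small}
\|\cG F^*\|_1+|\Lambda F^*|\le C\e\qquad\text{for }F^*=F^\lambda-(\phi,0)\text{ and }F^*=F^\nu .
\end{equation}
By Lemma \ref{Lapp} and \eqref{ball}, $F^*=\e F_1+\e^2F_2+O(\e^3)$, where $F_1$ and $F_2$ contain only harmonics $k\le3$. As in the proof of Lemma \ref{Lapp}, we can solve
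\[
Du_1+\Lambda_1(\phi,0)=F_1,\qquad Du_2+\Lambda_2(\phi,0)=F_2-Q_1u_1,
\]
with $u_1,u_2\perp\phi$ bounded in every $C^\ell$. Then $\e u_1+\e^2u_2$ and $\e\Lambda_1+\e^2\Lambda_2$ solve the problem of Proposition \ref{Pwave} for $F^*$, up to an error $O(\e^3)$. If $d$ in \eqref{ball} is large enough, \eqref{Gest} shows that the correction due to this error is $O(\e)$. This proves \eqref{small}.

Thus \eqref{2x2} has a unique solution, and $|\dot\lambda|+|\dot\nu|\le C\e^{-2}\|g\|_d$. By \eqref{Gest},
\[
\|u\|_\ell\le C_\ell\,\e^{-6}\big(\|g\|_{\ell+d}+\|z\|_{\ell+d}\|g\|_d\big).
\]
We find $\zeta$ from Lemma \ref{LC}. By \eqref{dio1}, this costs a further factor $C\e^{-2}$. Finally \eqref{good} gives $\dot Z=\cR(Z)g$, and \eqref{Rest} follows from \eqref{tame} and the product inequality. Continuity in $Z$ is obtained by applying \eqref{Gest} to the difference of two solutions.
\end{proof}

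\section{Existence of Periodic Jets}\label{S5}

We now fix $d$ so that all the preceding estimates hold. Let $S_\theta$, $\theta\ge1$, be smoothing operators on the space of variations $\dot Z$, with
\[
\|S_\theta\dot Z\|_{\ell+\ell'}\le C_{\ell,\ell'}\theta^{\ell'}\|\dot Z\|_\ell,\qquad
\|\dot Z-S_\theta\dot Z\|_\ell\le C_{\ell,\ell'}\theta^{-\ell'}\|\dot Z\|_{\ell+\ell'} .
\]
To construct them, take the usual smoothing operators on $\mathbb S$, symmetrize, and replace the normal component $\zeta^s$ of a vector field by $\zeta^s-s\,\zeta^s(t,1)$. The last two operations are projections which are bounded in every $C^\ell$.

\begin{proposition}\label{PNM}
Let $\omega\in\Omega$, with $\e_0$ small. For each $\e$ satisfying \eqref{range} there is a smooth $z$ with $\cF(Z^a+z)=0$. It depends continuously on $\e$, and $\|z\|_\ell\le C_\ell\e_0^{10}$ for all $\ell$.
\end{proposition}

\begin{proof}
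Put $T_0=\e_0^{-10}$, $T_{i+1}=T_i^{3/2}$ and $\theta_i=T_i^{1/d}$. Starting from $z_0=0$, define
\[
Z^{(i)}=Z^a+z_i,\qquad \dot Z_i=\cR(Z^{(i)})\cF(Z^{(i)}),\qquad z_{i+1}=z_i-S_{\theta_i}\dot Z_i.
\]
We prove by induction that
\begin{equation}\label{ind}
\|\cF(Z^{(i)})\|_0\le T_i^{-8},\qquad 1+\|z_i\|_{100d}\le T_i^7,\qquad \|z_i\|_{2d}\le\sum_{i'<i}T_{i'}^{-5}.
\end{equation}
The last bound implies \eqref{ball}. For $i=0$, \eqref{ind} follows from Lemma \ref{Lapp}.

Assume \eqref{ind} for some $i$. For every $\ell\ge3d$, \eqref{tame} and \eqref{Rest} give
\[
\|\cF(Z^{(i)})\|_{\ell-d}\le C_\ell(1+\|z_i\|_\ell),\qquad \|\dot Z_i\|_{\ell-2d}\le C_\ell T_i(1+\|z_i\|_\ell).
\]
Hence
\begin{equation}\label{high}
1+\|z_{i+1}\|_\ell\le C_\ell T_i^3(1+\|z_i\|_\ell).
\end{equation}
With $\ell=100d$ this proves the second bound for $i+1$, since $CT_i^{10}\le T_{i+1}^7$ when $T_0$ is large.

Interpolating between the norms of order $0$ and $99d$, we get
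\[
\|\cF(Z^{(i)})\|_{2d}\le CT_i^{(-8\cdot97+7\cdot2)/99}\le CT_i^{-7.5}.
\]
Therefore $\|\dot Z_i\|_d\le CT_i^{-6.5}$ and $\|S_{\theta_i}\dot Z_i\|_{2d}\le CT_i^{-5.5}\le T_i^{-5}$. This proves the third bound.

Finally, since $\cT(Z^{(i)})\dot Z_i=\cF(Z^{(i)})$, Taylor's formula gives
\[
\cF(Z^{(i+1)})=-\cS(Z^{(i)})\dot Z_i+D\cF(Z^{(i)})(1-S_{\theta_i})\dot Z_i+O(\|S_{\theta_i}\dot Z_i\|_d^2)
\]
in $C^0$. The first term is at most $CT_i^{-14}$, by \eqref{Serr}. The second is at most $C\theta_i^{-97d}\|\dot Z_i\|_{98d}\le CT_i^{-89}$. The third is at most $CT_i^{-13}$. Their sum is less than $T_i^{-12}=T_{i+1}^{-8}$, and the induction is complete.

For any fixed $\ell\ge3d$, we have $C_\ell\le T_i^{1/2}$ except for a bounded number of indices $i$. So \eqref{high} yields $1+\|z_i\|_\ell\le C_\ell'T_i^7$ for all $i$. Interpolating between $\|z_{i+1}-z_i\|_0\le T_i^{-5}$ and $\|z_{i+1}-z_i\|_{4\ell}\le C_\ell T_i^{10.5}$, we obtain $\|z_{i+1}-z_i\|_\ell\le C_\ell T_i^{-1}$. Thus $z_i$ converges in every $C^\ell$, uniformly in $\e$, to a limit $z$ with the stated bounds. Each $z_i$ is continuous in $\e$, and hence so is $z$.
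\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega\in\Omega$, and let $\lambda(\e)$ be the counterterm of the solution in Proposition \ref{PNM}. By \eqref{lam} and \eqref{range},
\[
\lambda(\e)/\e=2j\tau(\e_0^2-\e^2)+O(\e_0^4).
\]
At $\e=\e_0\pm\e_0^2$, the right side equals $\mp4j\tau\e_0^3+O(\e_0^4)$. Since $\tau\neq0$ and $\lambda$ is continuous, there is an $\e$ in between with $\lambda(\e)=0$.

For this $\e$, the function $w=W\circ H^{-1}$ satisfies the hypotheses of Lemma \ref{Lred}. We therefore have a smooth jet of period $L=2\pi\beta/\nu$. Moreover $\nu=j+O(\e^2)$, and $w=\e\phi+O(\e^2)$ in every $C^\ell$. This gives \eqref{asym1}. Since $P=-\kappa(2w+yw_y)+O(\e^2)$ and $r=y(1+O(\e))$, we also get \eqref{asym2}. The first Fourier coefficient of $R$ is not zero, so $L$ is the least period.

In the coordinates $(t,s)$ the Mach lines are $t\pm\omega s=\mathrm{const}$. A round trip from the axis thus increases $t$ by $2\omega$, whereas a period corresponds to $2\pi$. This proves the last assertion.
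\end{proof}

\section{Appendix}\label{S6}

Here we prove Lemma \ref{Lnd}. Let $\kappa=-1$, and take $Z^a$ along the curve $\omega=j+\tau\e^2+O(\e^4)$ on which $\lambda^a=0$. The identities below are identities between Taylor coefficients in $\e$, and only coefficients of order at most three are used.

By \eqref{bern}, $q=m$, so $P+mq=(1+m^2)/2$. Put $X=\xi/\nu$, and regard $\psi$ as a function of $(X,r)$. Then $m^2=(\psi_r^2-\psi_X^2)/r^2$, and the action $\iint I\,dX\,dy$ equals $-\frac12\iint(1+m^2)r\,dr\,dX$. So the problem becomes
\begin{equation}\label{M0}
(\psi_X/r)_X=(\psi_r/r)_r\quad\text{for }r<R(X),\qquad \psi=\mathrm{const},\ \ m=1\quad\text{on }r=R(X).
\end{equation}
This problem is invariant under $(X,r,\psi)\mapsto(\nu X,\nu r,\nu^2\psi)$. We use this scaling to make the period in $X$ equal to $2\pi$. The first Fourier coefficient of $R$ is then $j\e+O(\e^3)$. We take it as a new parameter, again called $\e$. This multiplies $\tau$, $d_{kn}$ and $\tau_k$ by the same positive number. By the parity statement in Lemma \ref{Lapp},
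\[
R=j+\e\cos X+\e^2(r_0+r_2\cos2X)+O(\e^3).
\]

\emph{Step 1: the surface.} The functions $rJ_1(kr)\cos kX$ solve the equation in \eqref{M0}. Apply Green's formula to such a function and to $\psi$ minus its boundary value. The axis contributes nothing when $k\ge1$. On the surface, $(\psi_r+R'\psi_X)/r=\sqrt{1-R'^2}$. Hence
\begin{equation}\label{green}
\int_0^{2\pi}\sqrt{1-R'^2}\;R\,J_1(kR)\cos kX\,dX=0,\qquad k=1,2.
\end{equation}
Put $R=j+\varrho$ and $\vartheta=J_0(2j)/J_1(2j)$. From $(rJ_1(kr))'=krJ_0(kr)$ and $J_0'=-J_1$ we obtain
\begin{align*}
RJ_1(R)&=jJ_1(j)\big(1-\tfrac12\varrho^2-\tfrac1{6j}\varrho^3+O(\varrho^4)\big),\\
RJ_1(2R)&=jJ_1(2j)\big(1+2\vartheta\varrho+(\vartheta/j-2)\varrho^2+O(\varrho^3)\big).
\end{align*}
Also,
\[
\sqrt{1-R'^2}=1-\tfrac12\e^2\sin^2X-2\e^3r_2\sin X\sin2X+O(\e^4).
\]
The terms of order $\e^2$ in \eqref{green} for $k=2$, and those of order $\e^3$ for $k=1$, give
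\[
r_2=\frac{3}{8\vartheta}-\frac1{4j},\qquad r_0=-\frac32r_2-\frac1{8j}.
\]

\emph{Step 2: the rotation number.} The characteristics of \eqref{M0} are $X\pm r=\mathrm{const}$. Since $r=0$ on $s=0$, we have
\[
X\pm r=f(t\pm\omega s),\qquad f(\sigma)=\sigma+\e f_1\sin\sigma+\e^2f_2\sin2\sigma+O(\e^3).
\]
Substituting this into $r=R(X)$ at $s=1$, we find
\[
f_1\sin j=1,\qquad f_2\sin2j=r_2+\tfrac12\cot j,\qquad \tau=r_0-\tfrac12\cot j .
\]
The power series of $J_0$ and $J_1$ give $J_0(2j)=-0.23753\ldots$ and $J_1(2j)=-0.30020\ldots$. To four decimals, $\vartheta=0.7912$, $\cot j=-1.1023$, $\sin j=0.6719$ and $\sin 2j=-0.9953$. Therefore
\begin{equation}\label{tauval}
\tau=\frac1{4j}-\frac9{16\vartheta}-\frac{\cot j}2\in(-0.06,-0.05),\qquad |f_1|<1.5,\qquad|f_2|<0.2 .
\end{equation}
In particular, $\tau\ne0$.

\emph{Step 3: the potentials.} Put $g=f'$, $g_\pm=g(t\pm\omega s)$ and $\Theta^2=r_s^2-X_s^2=\omega^2g_+g_-$. Let $\Psi$ be the variation of $\psi$ at fixed $(X,r)$; it is a multiple of $y\psi_r\dot w$. Both $\psi$ and $\Psi$ satisfy the equation in \eqref{M0}, which in the coordinates $(t,s)$ reads
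\[
\omega^2(\Psi_t/r)_t=(\Psi_s/r)_s.
\]
We have $m^2=(\psi_s^2-\omega^2\psi_t^2)/(\Theta r)^2$. On $s=1$, both $\psi$ and $m$ are constant. So the linearized boundary condition is $\Psi_s=(m_s/m)\Psi$. The equation for $\psi$ gives $(\psi_s/r)_s=0$ on $s=1$, whence $m_s/m=-\Theta_s/\Theta$ there.

The substitution $\Psi=r^{1/2}s^{3/2}u$ now brings the linearized problem to the form $\cL u=0$, with
\[
V=\frac34\Big(\frac{\Theta^2}{r^2}-\frac1{s^2}\Big),\qquad h=\Big(\frac{\Theta_s}{\Theta}+\frac{r_s}{2r}-\frac12\Big)\Big|_{s=1}.
\]
Only a constant multiplier preserves the first-order part of $\omega^2\partial_t^2-\Delta$. Hence these are the potentials of Lemma \ref{Lstr}. If $\bar g$ denotes the mean of $g$ over $[t-\omega s,t+\omega s]$, then $r=\omega s\bar g$, and
\[
V=\frac{3(g_+g_--\bar g^2)}{4s^2\bar g^2},\qquad
h=\frac\omega2\Big(\frac{g_+'}{g_+}-\frac{g_-'}{g_-}\Big)+\frac{g_++g_--2\bar g}{4\bar g}\quad(s=1).
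\]

Both expressions vanish when $g\equiv1$, for every $\omega$. To find $V_1,V_2,h_1,h_2$ we may therefore take $\omega=j$ and $g=1+\e f_1\cos\sigma+2\e^2f_2\cos2\sigma$. For complex $\e$ with $|\e|\le1/10$, \eqref{tauval} shows that $|g-1|$, $|g'|$ and $|g''|$ are at most $1/6$. The error bound for the trapezoidal rule and the mean value inequality give
\[
\big|\tfrac12(g_++g_-)-\bar g\big|\le\frac{j^2s^2}{18},\qquad \big|\tfrac12(g_+-g_-)\big|\le\frac{j|s|}{6}.
\]
It follows that $|g_+g_--\bar g^2|\le\frac{17}{108}j^2s^2$. Hence
\[
|V|\le\frac34\cdot\frac{36}{25}\cdot\frac{17}{108}\,j^2<1,\qquad |h|\le\frac j5+\frac15<1.
\]
By Cauchy's inequalities, $\|V_i\|_0\le10^i$ and $\|h_i\|_0\le10^i$ for $i=1,2$.

\emph{Step 4: the resonant sites.} Let $kj=j_n$ and $k'=k\pm1$. By \eqref{heth},
\[
|j_{n'}-k'j|\ge|\pi(n'-n)\mp j|-0.06.
\]
So, at $\omega=j$,
\[
\sum_{n'}|D_{k'n'}|^{-1}\le\sum_{i\in\Z}\big(|\pi i-j|-0.06\big)^{-2}<3 .
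\]
By \eqref{Qel} and \eqref{dkn}, $|d_{kn}(j)|\le300+2\cdot3\cdot30^2=5700$. On the other hand, $k\ge323$ by Lemma \ref{Lsites}(ii), so \eqref{tauval} gives $2j|\tau|k^2>25000$. Therefore $\tau_k\ne0$, and Lemma \ref{Lnd} is proved. \qed

\begin{thebibliography}{99}

\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, Compressible flows of jets and cavities, \emph{J. Differential Equations}, \textbf{56} (1985), 82--141.

\bibitem{Ba} D. Bambusi, Lyapunov center theorem for some nonlinear PDE's: a simple proof, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, \textbf{29} (2000), 823--837.

\bibitem{BB} M. Berti and P. Bolle, Cantor families of periodic solutions for completely resonant nonlinear wave equations, \emph{Duke Math. J.}, \textbf{134} (2006), 359--419.

\bibitem{CKY1} G.-Q. Chen, V. Kukreja and H. Yuan, Stability of transonic characteristic discontinuities in two-dimensional steady compressible Euler flows, \emph{J. Math. Phys.}, \textbf{54} (2013), 021506.

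\bibitem{CKY2} G.-Q. Chen, V. Kukreja and H. Yuan, Well-posedness of transonic characteristic discontinuities in two-dimensional steady compressible Euler flows, \emph{Z. Angew. Math. Phys.}, \textbf{64} (2013), 1711--1727.

\bibitem{CQ} S. Chen and A. Qu, Interaction of rarefaction waves in jet stream, \emph{J. Differential Equations}, \textbf{248} (2010), 2931--2954.

\bibitem{CF} R. Courant and K. O. Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, New York, 1948.

\bibitem{CW} W. Craig and C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.}, \textbf{46} (1993), 1409--1498.

\bibitem{DY} M. Ding and H. Yuan, Stability of transonic jets with strong rarefaction waves for two-dimensional steady compressible Euler system, arXiv:1801.04791.

\bibitem{Go} I. J. Good, The fractional dimensional theory of continued fractions, \emph{Proc. Cambridge Philos. Soc.}, \textbf{37} (1941), 199--228.

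\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.}, \textbf{7} (1982), 65--222.

\bibitem{He} H. W. Hethcote, Bounds for zeros of some special functions, \emph{Proc. Amer. Math. Soc.}, \textbf{25} (1970), 72--74.

\bibitem{IP} G. Iooss and P. I. Plotnikov, Small divisor problem in the theory of three-dimensional water gravity waves, \emph{Mem. Amer. Math. Soc.}, \textbf{200} (2009), no. 940.

\bibitem{IPT} G. Iooss, P. I. Plotnikov and J. F. Toland, Standing waves on an infinitely deep perfect fluid under gravity, \emph{Arch. Ration. Mech. Anal.}, \textbf{177} (2005), 367--478.

\bibitem{Kh} A. Ya. Khinchin, \emph{Continued Fractions}, University of Chicago Press, Chicago, 1964.

\bibitem{KYZ} V. Kukreja, H. Yuan and Q. Zhao, Stability of transonic jet with strong shock in two-dimensional steady compressible Euler flows, \emph{J. Differential Equations}, \textbf{258} (2015), 2572--2617.

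\bibitem{Li} Y. Li, The jet problem for three-dimensional axisymmetric compressible subsonic flows with large vorticity, arXiv:2405.10334.

\bibitem{Mo1} J. Moser, A new technique for the construction of solutions of nonlinear differential equations, \emph{Proc. Nat. Acad. Sci. U.S.A.}, \textbf{47} (1961), 1824--1831.

\bibitem{Mo2} J. Moser, Convergent series expansions for quasi-periodic motions, \emph{Math. Ann.}, \textbf{169} (1967), 136--176.

\bibitem{Pa} D. C. Pack, A note on Prandtl's formula for the wave-length of a supersonic gas jet, \emph{Quart. J. Mech. Appl. Math.}, \textbf{3} (1950), 173--181.

\bibitem{PR} A. Pandey and T. Raja Sekhar, Sonic-supersonic jet flows from a straight two-dimensional nozzle with van der Waals equation of state, arXiv:2607.20203.

\bibitem{Pr} L. Prandtl, \"Uber die station\"aren Wellen in einem Gasstrahl, \emph{Phys. Z.}, \textbf{5} (1904), 599--601.

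\bibitem{TY} B. Temple and R. Young, The nonlinear theory of sound, arXiv:2305.15623.

\bibitem{WX} C. Wang and Z. Xin, Global smooth supersonic flows in infinite expanding nozzles, arXiv:1410.3937.

\bibitem{WY} Y.-G. Wang and H. Yuan, Weak stability of transonic contact discontinuities in three-dimensional steady non-isentropic compressible Euler flows, \emph{Z. Angew. Math. Phys.}, \textbf{66} (2015), 341--388.

\bibitem{Ze} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems, I, \emph{Comm. Pure Appl. Math.}, \textbf{28} (1975), 91--140.

\end{thebibliography}
\end{document}
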